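\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
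\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title[Rigidity results for derived autoequivalences]{Rigidity results in Chow groups for derived autoequivalences of hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a cohomologically trivial derived autoequivalence of a projective hyperk\"ahler variety $X$ has the same class in the integral Grothendieck group of $X\times X$ as a cohomologically trivial automorphism. For all known deformation types, and for all fourfolds, it follows that the action of a derived equivalence on Chow groups and on algebraic $K$-theory is determined by its action on cohomology. This extends a theorem of Huybrechts on K3 surfaces to higher dimensions.
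\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Derived autoequivalences and the Chow group}
We work over $\BC$. For a smooth projective variety $X$, we write $\Ch^*(X)$ for the Chow ring with $\BQ$-coefficients, $K_0(X)$ for the Grothendieck group with integer coefficients, and $\Db(X)$ for the bounded derived category of coherent sheaves. An exact $\BC$-linear equivalence $\Phi:\Db(X)\to\Db(X')$ has a Fourier--Mukai kernel $K\in\Db(X\times X')$. The Mukai vector
\[
v(K)=\ch(K)\sqrt{\td(X\times X')}\in\Ch^*(X\times X')
\]
is a correspondence, and it induces isomorphisms $\Phi^{\Ch}$ on Chow groups and $\Phi^H$ on rational cohomology. The problem considered in this paper is whether $\Phi^H$ determines $\Phi^{\Ch}$ when $X$ is hyperk\"ahler.

By a hyperk\"ahler variety we mean a simply connected smooth projective variety $X$, of dimension $2n$, such that $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$. Its Chow groups are infinite dimensional in the sense of Mumford. It also has many autoequivalences with $\Phi^H=\id$, such as the $\BP^n$-twists of Huybrechts and Thomas \cite{HT1} attached to line bundles. The conjectures of Bloch and Beilinson predict that every $\Phi$ with $\Phi^H=\id$ acts trivially on the graded pieces of the conjectural filtration of $\Ch^*(X)$. One cannot check this on generators, because no generators of the group of such $\Phi$ are known in general. For K3 surfaces this group is the subject of a conjecture of Bridgeland \cite{Br2}.

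For K3 surfaces, Huybrechts \cite{H3} proved that $\Phi^H$ does determine $\Phi^{\Ch}$. His theorem underlies the work of Li--Yu--Zhang \cite{LYZ} and Chen--Li \cite{CL} on Bloch's conjecture for autoequivalences of K3 surfaces. Abelian surfaces are treated by Chen--Li--Zhang \cite{CLZ}. In higher dimensions, $\Phi^H$ has been studied by Taelman \cite{Tae} and Beckmann \cite{Bec}, and the homological motives of derived equivalent varieties of $K3^{[n]}$-type have been compared by Maulik--Shen--Yin \cite{MSY}. We know of no result in the literature that controls $\Phi^{\Ch}$ for an arbitrary cohomologically trivial $\Phi$ when $n\geq2$, even for Hilbert squares of K3 surfaces.

\subsection{A rigidity theorem}
From now on $X$ is a hyperk\"ahler variety of dimension $2n$. Let $\SH(X)\subset H^*(X,\BQ)$ be the subalgebra generated by $H^2(X,\BQ)$. Let $\Aut_0(X)$ be the group of automorphisms of $X$ acting trivially on $H^2(X,\BQ)$. It is finite \cite[Proposition 9.1]{H1}. We write $\Gamma_f\subset X\times X$ for the graph of an automorphism $f$. Our main result is proved in \S\ref{ss:proof}.

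\begin{thm}\label{th:main}
Let $\Phi$ be an autoequivalence of $\Db(X)$ with kernel $K$. If $\Phi^H$ is the identity on $\SH(X)$, then there is $f\in\Aut_0(X)$ such that
\[
[K]=[\cO_{\Gamma_f}]\in K_0(X\times X).
\]
In particular, $v(K)=[\Gamma_f]$ in $\Ch^*(X\times X)$.
\end{thm}

There is no assumption on the deformation type, the second Betti number or the Picard number of $X$.

Since the theorem is an identity of correspondences, $\Phi$ acts as $f_*$ on the Chow groups, on the higher Chow groups with $\BQ$-coefficients, and on the integral groups $K_i(X)$ for all $i$. Thus the group of cohomologically trivial autoequivalences acts on all of these through a finite group of automorphisms of $X$. No passage to the graded pieces of a filtration is needed.

The theorem also has content in cohomology. The subspace $\SH(X)$ is preserved by all autoequivalences \cite{Tae}, and Theorem \ref{th:main} says that the kernel of this representation acts on $H^*(X,\BQ)$ through $\Aut_0(X)$.

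We do not prove the further prediction of Bloch's conjecture, which concerns zero-cycles and assumes only that $\Phi$ is symplectic.

\subsection{The known deformation types}\label{ss:known}
The group $\Aut_0(X)$, together with its action on cohomology, is a deformation invariant \cite[Theorem 2.1]{HaT}. It is trivial for $K3^{[n]}$-type by Beauville \cite{Bea}, and for OG10-type by Mongardi--Wandel \cite{MW}. It acts faithfully on $H^*(X,\BQ)$ for generalized Kummer type by Oguiso \cite{Og}, for OG6-type by \cite{MW}, and for every hyperk\"ahler fourfold by Jiang--Liu \cite{JL}. In these cases we get a complete answer to the problem.

\begin{thm}\label{th:known}
Assume that $X$ is of $K3^{[n]}$, generalized Kummer, OG6 or OG10 type, or that $\dim X=4$. Let $\Phi,\Psi:\Db(X)\to\Db(X')$ be equivalences with kernels $K,K'$, where $X'$ is smooth and projective. The following are equivalent.
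\begin{enumerate}
\item[(a)] $\Phi^H=\Psi^H$.
\item[(b)] $v(K)=v(K')$ in $\Ch^*(X\times X')$.
\item[(c)] $[K]=[K']$ in $K_0(X\times X')$.
\end{enumerate}
If $X$ is of $K3^{[n]}$ or OG10 type, they hold as soon as $\Phi^H$ and $\Psi^H$ agree on $\SH(X)$.
\end{thm}

So every group relation among autoequivalences of these varieties that holds in cohomology also holds modulo rational equivalence.

\subsection{Twisted formal deformations}
The outline of the proof is that of Huybrechts \cite{H3}, which rests on the work of Huybrechts--Macr\`i--Stellari \cite{HMS2}. One deforms the kernel along a non-projective formal deformation of $X$, determines it on the generic fiber, and specializes its class in $K_0$. For K3 surfaces the middle step uses the classification of spherical and semi-rigid objects on the generic fiber. In higher dimensions the generic fiber carries all hyperholomorphic sheaves, and we know of no such classification.

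We avoid this difficulty by deforming $X$ and, at the same time, the trivial $\Gm$-gerbe on $X$. That a twist can remove unwanted objects is familiar from \cite{HMS1}, where it removes the spherical objects of a K3 surface. Our twist has infinite order, and it removes every sheaf of positive dimension from the generic fiber (Proposition \ref{prop:finite}). The kernel still deforms, by Pridham's semiregularity theorem for Artin stacks \cite{Pri}. On the generic fiber it must then take points to points, so it is a line bundle on a graph. Rational equivalence enters only through the elementary Lemma \ref{lem:sp}, which does not require the deformation to be algebraizable.

\subsection{Calabi--Yau threefolds}
The analog of Theorem \ref{th:known} fails for Calabi--Yau threefolds. By Griffiths \cite{Gri}, a very general quintic threefold contains two lines $\ell,\ell'$ whose difference is nonzero in $\Ch^2$. The sheaves $\cO_\ell$ and $\cO_{\ell'}$ are spherical and have the same cohomological Mukai vector, so their spherical twists agree on cohomology. But the two twists send $[\cO]$ to $[\cO]+[\cO_\ell]$ and $[\cO]+[\cO_{\ell'}]$ respectively, and hence differ on the Chow group.

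\section{Twisted formal deformations}

This section constructs the deformation and gives a criterion for a Fourier--Mukai kernel to extend over it. Put $Y=X\times X$, with projections $p_1,p_2$. For a cohomology class $a$ on $X$, we write $a_i=p_i^*a$. We fix an ample class $H$ on $X$.

\subsection{Twisted sheaves and specialization}\label{ss:twisted}
Let $R=\BC[[t]]$ and $R_r=R/t^{r+1}$. The Kuranishi space $\Def(X)$ is smooth, with tangent space $H^1(X,T_X)$. Given $\xi\in H^1(X,T_X)$, choose an arc in $\Def(X)$ with tangent vector $\xi$. By GAGA, the analytic and algebraic infinitesimal deformations of $X$ are the same. So the arc gives compatible smooth proper schemes $X_r$ over $R_r$, that is, a smooth proper formal scheme $\cX$ over $\Spf R$. Put $\cY=\cX\times_R\cX$ and $Y_r=X_r\times_{R_r}X_r$.

Fix a finite affine open cover $(U_i)$ of $X$. The class $\bar\sigma$ spans $H^2(X,\cO_X)$. As $H^3(X,\cO_X)=0$, a \v Cech cocycle representing $\bar\sigma$ lifts to a cocycle $(a_{ijk})$ with values in $\cO_\cX$. Given $\lambda\in\BC$, define multiplicative cocycles on $\cX$ and on $\cY$ by
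\[
\alpha_{ijk}=\exp(\lambda t\,a_{ijk}),\qquad \beta=p_1^*\alpha^{-1}\cdot p_2^*\alpha .
\]
An $\alpha$-twisted sheaf is a collection of $\cO_\cX$-modules on the $U_i$, with gluing isomorphisms satisfying $\varphi_{ij}\varphi_{jk}\varphi_{ki}=\alpha_{ijk}$. We define $\beta$-twisted sheaves on $\cY$ in the same way. On an affine open subset, each cocycle is the coboundary of a cochain congruent to $1$ modulo $t$, so there we may ignore the twist. A twisted sheaf killed by $t$ is an ordinary sheaf on $X$ or on $Y$.

We call a twisted coherent sheaf \emph{$t$-torsion} if it is killed by a power of $t$. For a $\beta$-twisted coherent sheaf $F$ on $\cY$, let $F[t]$ be the kernel of multiplication by $t$, and set
\[
\spe(F)=[F/tF]-[F[t]]\in K_0(Y).
\]
The untwisted form of the next lemma is \cite[Remark 2.7]{HMS2}.

\begin{lem}\label{lem:sp}
The map $\spe$ is additive in short exact sequences and vanishes on $t$-torsion sheaves. If $\cK$ is a $\beta$-twisted perfect complex on $\cY$ with derived restriction $K$ to $Y$, then
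\[
[K]=\sum_i(-1)^i\spe(\cH^i(\cK)).
\]
\end{lem}

\begin{proof}
Additivity is the snake lemma. If $tF=0$, then $F/tF=F=F[t]$, and every $t$-torsion sheaf is a successive extension of such sheaves. The formula follows from the exact sequences
\[
0\to\cH^i(\cK)/t\to\cH^i(K)\to\cH^{i+1}(\cK)[t]\to0.\qedhere
\]
\end{proof}

The same lemma holds for $\alpha$-twisted sheaves on $\cX$, also after a finite extension of $R$, with $t$ replaced by a uniformizer.

\subsection{The choice of the deformation}
For a perfect complex $E$ on a smooth projective variety $V$, let $\At(E)\in\Ext^1(E,E\otimes\Omega^1_V)$ be the Atiyah class. The semiregularity maps of Buchweitz and Flenner \cite{BF1} are, up to sign,
\[
\tau_q:\Ext^2(E,E)\to H^{q+2}(V,\Omega^q_V),\qquad e\mapsto\frac1{q!}\tr\big(\At(E)^q\circ e\big).
\]
We denote contraction with a class $\xi\in H^1(V,T_V)$ by $\xi\lrcorner$. It is a derivation of the Hodge cohomology ring, and by \cite[\S4]{BF1},
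\begin{equation}\label{eq:BF}
\tau_q(\xi\lrcorner\At(E))=\pm\,\xi\lrcorner\ch_{q+1}(E).
\end{equation}

\begin{prop}\label{prop:finite}
One can choose $\xi$ and $\lambda$ so that every $\alpha$-twisted coherent sheaf on $\cX$ that is flat over $R$ is supported on a finite subset of $X$.
\end{prop}

\begin{proof}
Let $A^p\subset H^p(X,\Omega_X^p)$ be the $\BQ$-span of the classes of algebraic cycles. This is a countable set. Avoiding countably many proper linear subspaces, we can choose $\xi$ with the following property.
\begin{enumerate}
\item[(i)] If $\gamma\in A^p$ and $\xi\lrcorner\gamma=0$, then $\xi'\lrcorner\gamma=0$ for all $\xi'\in H^1(X,T_X)$.
\end{enumerate}
Avoiding countably many numbers, we can then choose $\lambda$ with the following property.
\begin{enumerate}
\item[(ii)] If $\gamma\in A^p$, $\gamma'\in A^{p+1}$ and $\xi\lrcorner\gamma'=\pm\lambda\bar\sigma\gamma$, then $\bar\sigma\gamma=0$.
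\end{enumerate}

Let $F\neq0$ be as in the statement, and put $F_0=F/tF$. By Nakayama's lemma, $F$ and $F_0$ have the same support. The obstruction to extending $F_0$ to a twisted sheaf on $X_1$, flat over $R_1$, is
\[
\xi\lrcorner\At(F_0)\pm\lambda\bar\sigma\cdot\id\in\Ext^2(F_0,F_0);
\]
see \cite[\S6]{Tod}. Indeed, the first term is the untwisted obstruction \cite{HT2}. When it is computed as a \v Cech cocycle, by lifting a locally free resolution and its gluing maps over the $U_i$, the twist changes only the component on triple intersections, and changes it by $\pm\lambda a_{ijk}\cdot\id$. The obstruction vanishes because $F/t^2F$ is such an extension. Applying $\tau_q$ and using \eqref{eq:BF}, we obtain
\begin{equation}\label{eq:first}
\xi\lrcorner\ch_{q+1}(F_0)=\pm\lambda\bar\sigma\ch_q(F_0)
\end{equation}
for $q\geq0$. This also holds for $q=-1$, where both sides are zero.

Let $p$ be the codimension of the support of $F_0$. Then $\ch_{p-1}(F_0)=0$, and $\gamma=\ch_p(F_0)$ is the class of a nonzero effective cycle. By \eqref{eq:first} for $q=p-1$ and (i), we have $\xi'\lrcorner\gamma=0$ for all $\xi'$. By \eqref{eq:first} for $q=p$ and (ii), we have $\bar\sigma\gamma=0$, and complex conjugation gives $\sigma\gamma=0$. Hence
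\[
0=\xi'\lrcorner(\sigma\gamma)=(\xi'\lrcorner\sigma)\,\gamma\qquad\text{for all }\xi'\in H^1(X,T_X).
\]
Since $\sigma$ is symplectic, the classes $\xi'\lrcorner\sigma$ exhaust $H^1(X,\Omega^1_X)$. So $H\gamma=0$. As $H$ is ample and $\gamma$ is effective and nonzero, this forces $p=2n$.
\end{proof}

We fix such $\xi$ and $\lambda$ for the rest of the paper.

\subsection{Deformation of kernels}
A perfect complex is \emph{semiregular} if the map $\tau=(\tau_q)_{q\geq0}$ is injective. The following fact is known (see for example \cite{Bai}), and we recall the argument.

\begin{lem}\label{lem:semireg}
The kernel $K$ of an autoequivalence of $\Db(X)$ is semiregular.
\end{lem}

\begin{proof}
Put $d=4n-2$. The canonical bundle of $Y$ is trivial. So the Serre dual of $\tau$ is, up to a sign on each summand, the map
\[
\bigoplus_qH^{d-q}(Y,\wedge^qT_Y)\to\Ext^d(K,K),\qquad w\mapsto w\lrcorner\exp(\At(K)).
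\]
Under the Hochschild--Kostant--Rosenberg isomorphism, this is the natural map $\HH^d(Y)\to\Ext^d(K,K)$; see \cite[\S4]{Cal} and \cite{BF2}. Its restriction to $\HH^d(X)\otimes1$ is the map $\Ext^d(\cO_\Delta,\cO_\Delta)\to\Ext^d(K,K)$ given by convolution with $K$. Convolution with $K$ is an autoequivalence of $\Db(Y)$, so this restriction is bijective. Thus the dual of $\tau$ is surjective.
\end{proof}

We use the following result, which is the first theorem in the introduction of \cite{Pri}. For a stack, the cohomology of $\Omega^j$ is that of the $j$-th exterior power of the cotangent complex.

\begin{thm}[Pridham]\label{th:pri}
Let $A$ be a local Artinian $\BC$-algebra, $I\subset A$ an ideal with $I^2=0$, and $\cW$ a smooth Artin stack over $A$. Let $E$ be a perfect complex on $\cW\otimes_AA/I$, and let $o(E)\in\Ext^2(E,E\otimes I)$ be the obstruction to extending it to $\cW$. Then the image of $\ch_p(E)$ in
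\[
H^{2p}(\cW(\BC),A)\simeq H^{2p}(\cW,\Omega^\bullet_{\cW/A})
\]
lies in the step $F^p$ of the Hodge filtration if and only if $o(E)$ is killed by the composite
\begin{equation}\label{eq:pri}
\Ext^2(E,E\otimes I)\xrightarrow{\ \tau_{p-1}\ }H^{p+1}(\cW,I\Omega^{p-1}_{\cW/A})\longrightarrow H^{2p}(\cW,\Omega^{<p}_{\cW/A}).
\end{equation}
\end{thm}

Let $\cG_r\to X_r$ be the $\Gm$-gerbe defined by $\alpha$, and put $\cW_r=\cG_r\times_{R_r}\cG_r$. Then $\beta$-twisted perfect complexes on $Y_r$ are the same as perfect complexes of weight $(-1,1)$ on $\cW_r$. We have $\cG_0=X\times B\Gm$. If $\zeta\in H^2(B\Gm,\BQ)$ is the first Chern class of the character of weight $1$, then
\[
H^*(\cW_0(\BC),\BQ)=H^*(Y,\BQ)[\zeta_1,\zeta_2].
\]

\begin{lem}\label{lem:degen}
For $A=R_r$, $I=(t^r)$ with $r\geq1$, and $\cW=\cW_r$, the second map in \eqref{eq:pri} is injective.
\end{lem}

\begin{proof}
We follow Deligne's length argument \cite[\S5]{Del}. The cotangent complex of $B\Gm$ is $\cO[-1]$, so $H^i(B\Gm,\Omega^j)$ is $\BC$ for $i=j$ and is zero otherwise. Hence the numbers $h^{j,i}=\dim H^i(\cW_0,\Omega^j)$ with $i+j=k$ add up to the Betti number $b_k$ of $\cW_0$. Filtering by powers of $t$ gives
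\[
\operatorname{length}H^i(\cW_r,\Omega^j_{\cW_r/R_r})\leq(r+1)h^{j,i}.
\]
The de Rham cohomology of $\cW_r/R_r$ in degree $k$ has length $(r+1)b_k$. So, for every $r$, all these inequalities are equalities and the Hodge spectral sequence degenerates. The equalities for $r-1$ and $r$ show that $H^i(\cW_r,I\Omega^j)\to H^i(\cW_r,\Omega^j)$ is injective. The degeneration shows that $H^{p+1}(\cW_r,\Omega^{p-1})\to H^{2p}(\cW_r,\Omega^{<p})$ is injective.
\end{proof}

\begin{prop}\label{prop:deform}
Let $K$ be the kernel of an autoequivalence of $\Db(X)$, and let $v\in H^*(Y,\BQ)$ be the cohomology class of $v(K)$. Assume the following.
\begin{enumerate}
\item[(a)] The class $v$ lies in $H^{4n}(Y,\BQ)$, and it is a Hodge class on $X_s\times X_s$ for every small deformation $X_s$ of $X$.
\item[(b)] We have $(b_1-b_2)v=0$ for all $b\in H^2(X,\BQ)$.
\end{enumerate}
Then $K$ is the derived restriction of a $\beta$-twisted perfect complex $\cK$ on $\cY$.
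\end{prop}

\begin{proof}
Regard $K$ as a complex of weight $(-1,1)$ on $\cW_0$. Its Chern character there is
\[
c=e^{\zeta_2-\zeta_1}\cdot v\cdot\td(Y)^{-1/2}.
\]
We claim that $c$ lies in $\prod_pF^pH^{2p}(\cW_r,\Omega^\bullet)$ for every $r$.

By (a), and because $\Def(X)$ is reduced, $v$ is a section of the Hodge bundle $F^{2n}$ over $\Def(X)$. So $v\in F^{2n}H^{4n}(Y_r,\Omega^\bullet)$. The class $\td(Y)^{-1/2}$ is a polynomial in the Chern classes of $T_{Y_r/R_r}$, so it lies in $\prod_pF^pH^{2p}$. Next, $F^1H^2(\cG_r,\Omega^\bullet)$ is the kernel of the map to $H^2(\cG_r,\cO)=H^2(X_r,\cO)$, and $H^2(X,R_r)=H^2(X_r,\Omega^\bullet)$ surjects onto the latter group. Hence there is $b\in H^2(X,R_r)$ with $\zeta+b\in F^1$. By (b),
\[
c=e^{(\zeta+b)_2-(\zeta+b)_1}\cdot v\cdot\td(Y)^{-1/2}.
\]
The Hodge filtration is multiplicative, and the claim follows.

Suppose that $K$ has been extended to a perfect complex $K^{(r-1)}$ on $\cW_{r-1}$. With $I=(t^r)\simeq\BC$, the obstruction $o$ to extending it to $\cW_r$ lies in
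\[
\Ext^2(K^{(r-1)},K^{(r-1)}\otimes I)=\Ext^2_{\cW_0}(K,K)=\Ext^2_Y(K,K).
\]
By the claim, Theorem \ref{th:pri} and Lemma \ref{lem:degen}, all the semiregularity maps of $K$ on $\cW_0$ kill $o$. Pulling back along $Y\to\cW_0=Y\times B\Gm^2$, we see that those of $K$ on $Y$ kill $o$. So $o=0$ by Lemma \ref{lem:semireg}. The resulting extension $K^{(r)}$ is perfect and of weight $(-1,1)$, since both properties can be checked modulo a nilpotent ideal.

Let $\cK=R\varprojlim K^{(r)}$, formed in the derived category of $\beta$-twisted $\cO_\cY$-modules. By \cite[Tag 0CQG]{St}, over each affine open subset $\Spf C\subset\cY$ it is given by a perfect complex of $C$-modules, and its derived restriction to $Y_r$ is $K^{(r)}$.
\end{proof}

\section{Proof of the rigidity theorem}

Throughout this section, $\Phi$ and $K$ are as in Theorem \ref{th:main}, and $v$ is the cohomology class of $v(K)$. We show that, modulo $t$-torsion, the deformation of $K$ is a single sheaf. The special fiber of this sheaf gives an effective cycle of class $v$, and positivity forces that cycle to be a graph.

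\subsection{The cohomology class of the kernel}

\begin{lem}\label{lem:v}
The class $v$ satisfies the conditions (a) and (b) of Proposition \ref{prop:deform}. Moreover, $p_{1*}v=p_{2*}v=1$.
\end{lem}

\begin{proof}
Let $\mathfrak g\subset\End(H^*(X,\BQ))$ be the Lie algebra of Looijenga--Lunts and Verbitsky, generated by the Lefschetz operators and their duals. We recall its properties from \cite{LL,Ver}. Its real form is the simple Lie algebra $\mathfrak{so}(4,b_2(X)-2)$. It preserves $\SH(X)$ and acts nontrivially, hence faithfully, on this subspace. It contains the degree operator (centered at $2n$) and cup product with each class of degree $2$. For every deformation $X_s$, its complexification contains the operator acting by $p-q$ on $H^{p,q}(X_s)$.

By Taelman \cite[Theorem A]{Tae}, $\Phi^H$ normalizes $\mathfrak g$. For $g\in\mathfrak g$, the elements $g$ and $\Phi^Hg(\Phi^H)^{-1}$ of $\mathfrak g$ agree on $\SH(X)$, so they are equal. Therefore $\Phi^H$ preserves the degree and the Hodge decomposition of every $X_s$, which gives (a). The correspondences $b_1v$ and $b_2v$ act by $a\mapsto\Phi^H(ba)$ and $a\mapsto b\,\Phi^H(a)$. These maps are equal, which gives (b).

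Finally, $p_{2*}v=\Phi^H(1)=1$. By (b) we have $\int_YvH_1^{2n}=\int_YvH_2^{2n}$, so also $p_{1*}v=1$.
\end{proof}

The next lemma is a variant of a classical argument on limits of graphs of isomorphisms; compare \cite{Fuj}.

\begin{lem}\label{lem:graph}
If $Z$ is an effective $2n$-cycle on $Y$ with integer coefficients and cohomology class $v$, then $Z=\Gamma_f$ for some $f\in\Aut_0(X)$.
\end{lem}

\begin{proof}
Let $\omega$ be a K\"ahler form on $Y$, and put $s=\sigma_1-\sigma_2$. By Lemma \ref{lem:v},
\[
\int_Zs\wedge\bar s\wedge\omega^{2n-2}=0.
\]
On the smooth locus of a component of $Z$, the integrand is nonnegative and vanishes only where the restriction of $s$ does. So $\sigma_1^n=\sigma_2^n$ on each component, and a component dominates one factor if and only if it dominates the other. Since $Z$ has degree $1$ over each factor, we get $Z=\Gamma+Z'$, where $\Gamma$ is the closure of the graph of a birational map $f:X\dashrightarrow X$ and $Z'$ is effective. As $X$ has trivial canonical bundle, $f$ is an isomorphism in codimension $1$.

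Pushing forward the identity $H_1v=H_2v$ by $p_1$ and by $p_2$ gives
\[
H=f^*H+D,\qquad H=f_*H+D',
\]
where $D=p_{1*}(H_2[Z'])$ and $D'=p_{2*}(H_1[Z'])$ are classes of effective $\BQ$-divisors, possibly zero. Applying $f^*$ to the second equality, we find $D+f^*D'=0$. So $D=0$ and $f^*H=H$. An isomorphism in codimension $1$ that preserves an ample class is an automorphism. Now
\[
\int_{\Gamma}(H_1+H_2)^{2n}=2^{2n}\int_XH^{2n}=\int_Yv\,(H_1+H_2)^{2n}.
\]
Since $H_1+H_2$ is ample, $Z'=0$. The identity $(b_1-b_2)[\Gamma_f]=0$ then shows that $f^*b=b$ for all $b\in H^2(X,\BQ)$.
\end{proof}

\subsection{The generic fiber}
By Lemma \ref{lem:v} and Proposition \ref{prop:deform}, we can fix a $\beta$-twisted perfect complex $\cK$ on $\cY$ that restricts to $K$.

We denote rigid analytic generic fibers over $\BC((t))$ by a subscript $\eta$. On an affine open subset, passing to the generic fiber means inverting $t$. The space $\cX_\eta$ is smooth of dimension $2n$, and it is connected since $H^0(\cX,\cO_\cX)=R$. It is proper by \cite{Lut}. A point $x$ of $\cX_\eta$ has residue field $\kappa(x)=\BC((t^{1/e}))$ for some $e$, and it extends to a morphism $\Spf R'\to\cX$, where $R'=\BC[[t^{1/e}]]$. Let $\cK_x$ be the derived pullback of $\cK$ along $x\times\id:\cX_{R'}\to\cY$. The cocycle $x^*\alpha$ is trivial, so $\cK_x$ is an $\alpha$-twisted perfect complex.

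\begin{lem}\label{lem:point}
The generic fiber of $\cK_x$ is isomorphic to $\cO_y[m]$, for some $\kappa(x)$-rational point $y$ and some integer $m$.
\end{lem}

\begin{proof}
Let $x_0\in X$ be the reduction of $x$. The derived restriction of $\cK_x$ to $X$ is $E=\Phi(\cO_{x_0})$.

The quotient of $\cH^i(\cK_x)$ by its maximal $t$-torsion subsheaf can be viewed as an $\alpha$-twisted coherent sheaf on $\cX$, flat over $R$. By Proposition \ref{prop:finite}, there is a finite set $\Sigma\subset X$ outside which all the sheaves $\cH^i(\cK_x)$ are $t$-torsion. As $X$ is projective, $\Sigma$ is contained in an affine open subset $U=\Spf B$ of $\cX_{R'}$. Let $Q$ be the perfect complex of $B[1/t]$-modules given by $\cK_x|_U$. Its cohomology modules have finite dimension over $\kappa(x)$. If $Q$ were zero, Lemma \ref{lem:sp} would give $[E]=0$ in $K_0(X)$, which is impossible because $\Phi$ is an equivalence. So $Q\neq0$.

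The complex $\cE=\cK_x^\vee\otimes\cK_x$ is untwisted, and its cohomology sheaves are also $t$-torsion outside $\Sigma$. Each of them is thus an extension of a sheaf supported on $\Sigma$ by a $t$-torsion sheaf. It follows that
\[
R\Gamma(\cX_{R'},\cE)[1/t]=R\Gamma(U,\cE)[1/t]=\RHom(Q,Q).
\]
By the finiteness theorem for proper formal schemes, $R\Gamma(\cX_{R'},\cE)$ is a perfect complex of $R'$-modules. Its derived reduction to $\BC$ is
\[
\RHom(E,E)\simeq\RHom(\cO_{x_0},\cO_{x_0}).
\]
By semicontinuity,
\[
\Ext^i(Q,Q)=0\quad(i<0),\qquad\End(Q)=\kappa(x).
\]

We conclude as in \cite[Lemma 4.5]{H2}. The complex $Q$ is indecomposable, so it is supported at a single maximal ideal $y$. Let $i\leq j$ be the lowest and highest degrees in which it has cohomology. There is a nonzero map $H^j(Q)\to H^i(Q)$ factoring through $\kappa(y)$. The composite
\[
Q[j]\to H^j(Q)\to H^i(Q)\to Q[i]
\]
is nonzero, so $i=j$. It is then a nonzero endomorphism, hence an isomorphism. Therefore $H^i(Q)=\kappa(y)$, and $\kappa(y)=\End(Q)=\kappa(x)$.
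\end{proof}

\begin{prop}\label{prop:sheaf}
There is an integer $m$ such that $\cH^i(\cK)$ is $t$-torsion for all $i\neq-m$. Let $G$ be the quotient of $\cH^{-m}(\cK)$ by its maximal $t$-torsion subsheaf.
\begin{enumerate}
\item For every point $x$ of $\cX_\eta$, the restriction of $G_\eta$ to $p_1^{-1}(x)$ is the structure sheaf of a $\kappa(x)$-rational point.
\item The support of $G/tG$ has pure dimension $2n$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the following consequence of the local criterion of flatness; see \cite[Lemma 4.3]{Br1}. Let $A\to C$ be a flat local homomorphism of Noetherian local rings, and let $P$ be a bounded complex of finite $C$-modules. If $P\otimes^L_AA/\mathfrak m_A$ is concentrated in one degree, then $P$ is a module placed in that degree, and this module is flat over $A$.

Let $S^i\subset\cY_\eta$ be the support of $\cH^i(\cK)_\eta$. It is a closed analytic subset. Let $z\in S^i$ and $x=p_1(z)$. We apply the above fact to the local rings at $x$ and $z$. By Lemma \ref{lem:point}, the stalk of $\cK_\eta$ at $z$ is a single module, flat over the local ring at $x$, whose fiber over $x$ has length one. In particular $S^i$ has dimension $2n$ at $z$, and $-i$ is the integer that Lemma \ref{lem:point} attaches to $x$.

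It follows that the finitely many nonempty sets $p_1(S^i)$ form a partition of $\cX_\eta$. They are closed analytic subsets, by the proper mapping theorem \cite[\S9.6.3]{BGR}. Since $\cX_\eta$ is connected, exactly one $S^i$ is nonempty. This proves the first assertion, and (1) follows from Lemma \ref{lem:point}.

For (2), take an affine open subset $\Spf C\subset\cY$, over which $G$ is given by a finite module $M$ over the regular ring $C$. The minimal primes of the support of $M$ do not contain $t$. They have height $2n$, because $S^{-m}$ has pure codimension $2n$ in $\cY_\eta$. By Krull's principal ideal theorem, the minimal primes of the support of $M/tM$ have height $2n+1$ in $C$. So they define subvarieties of codimension $2n$ in $Y$.
\end{proof}

\subsection{Proof of the theorems}\label{ss:proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $m$ and $G$ be as in Proposition \ref{prop:sheaf}, and put $G_0=G/tG$. By Lemma \ref{lem:sp},
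\begin{equation}\label{eq:KG}
[K]=(-1)^m\spe(G)=(-1)^m[G_0].
\end{equation}
Let $Z$ be the fundamental cycle of $G_0$. It is an effective $2n$-cycle with cohomology class $\ch_{2n}(G_0)=(-1)^mv$. As $p_{1*}v=1$, the integer $m$ is even. By Lemma \ref{lem:graph}, $Z=\Gamma_f$ with $f\in\Aut_0(X)$. By Proposition \ref{prop:sheaf} (2), the support of $G_0$ is exactly $\Gamma_f$.

Let $\cZ\subset\cY$ be the closed formal subscheme defined by the annihilator of $G$. Its reduced special fiber is $\Gamma_f$, so $p_1:\cZ\to\cX$ is finite. We claim that it is an isomorphism. Let $\Spf A\subset\cX$ be a small nonempty affine open subset, with preimage $\Spf D\subset\cZ$. There $G$ is given by a faithful finite $D$-module $M$ without $t$-torsion. By Proposition \ref{prop:sheaf} (1), the fiber of $M[1/t]$ at each maximal ideal of $A[1/t]$ has dimension one. The ring $A[1/t]$ is reduced and Jacobson, so $M[1/t]$ is invertible over it. Hence
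\[
A\subset D\subset\End_{A[1/t]}(M[1/t])=A[1/t].
\]
Since $A$ is a regular domain and $D$ is finite over $A$, we have $D=A$. This proves the claim.

Thus $G=\iota_*N$, where $\iota:\cX\to\cY$ is a closed immersion lifting $(\id,f):X\to Y$, and $N$ is an $\iota^*\beta$-twisted coherent sheaf on $\cX$ whose generic fiber is invertible. The double dual $N^{\vee\vee}$ is locally a reflexive module of rank one over a regular ring, so it is invertible. The kernel and cokernel of $N\to N^{\vee\vee}$ are $t$-torsion. Let $L$ be the line bundle $N^{\vee\vee}/tN^{\vee\vee}$ on $X$. By \eqref{eq:KG} and Lemma \ref{lem:sp},
\[
[K]=\spe(\iota_*N^{\vee\vee})=[(\id,f)_*L].
\]
The pullback of $\sqrt{\td(Y)}$ along $(\id,f)$ is $\td(X)$. So the Grothendieck--Riemann--Roch theorem gives
\[
v(K)=(\id,f)_*\,e^{c_1(L)}\in\Ch^*(Y).
\]
The class $v$ has no component of degree $4n+2$, by Lemma \ref{lem:v}. Pushing forward by $p_1$, we get $c_1(L)=0$ in $H^2(X,\BQ)$. As $X$ is simply connected, $L$ is trivial. This proves both assertions of the theorem.
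\end{proof}

\begin{proof}[Proof of Theorem \ref{th:known}]
Clearly (c) implies (b), and (b) implies (a). Suppose that $\Phi^H$ and $\Psi^H$ agree on $\SH(X)$. By Theorem \ref{th:main}, the kernel of $\Psi^{-1}\circ\Phi$ has class $[\cO_{\Gamma_f}]$ for some $f\in\Aut_0(X)$. If (a) holds, then $f$ acts trivially on $H^*(X,\BQ)$, so $f=\id$ by the results recalled in \S\ref{ss:known}. If $X$ is of $K3^{[n]}$ or OG10 type, then $\Aut_0(X)$ is trivial, and $f=\id$ without assuming (a). In both cases, convolution with $[K']$ gives $[K]=[K']$.
\end{proof}

\begin{thebibliography}{HMS2}

\bibitem[Bai]{Bai} D. Z. Bai, \emph{Arinkin's sheaf and Hilbert schemes}, arXiv:2611.26699.

\bibitem[Bea]{Bea} A. Beauville, \emph{Some remarks on K\"ahler manifolds with $c_1=0$}, in Classification of algebraic and analytic manifolds, Progr. Math. 39, Birkh\"auser, 1983.

\bibitem[Bec]{Bec} T. Beckmann, \emph{Derived categories of hyper-K\"ahler manifolds: extended Mukai vector and integral structure}, Compos. Math. 159 (2023).

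\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer, R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem[Br1]{Br1} T. Bridgeland, \emph{Equivalences of triangulated categories and Fourier--Mukai transforms}, Bull. London Math. Soc. 31 (1999).

\bibitem[Br2]{Br2} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem[BF1]{BF1} R.-O. Buchweitz, H. Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compositio Math. 137 (2003).

\bibitem[BF2]{BF2} R.-O. Buchweitz, H. Flenner, \emph{The global decomposition theorem for Hochschild (co-)homology of singular spaces via the Atiyah--Chern character}, Adv. Math. 217 (2008).

\bibitem[Cal]{Cal} A. C\u ald\u araru, \emph{The Mukai pairing, II: the Hochschild--Kostant--Rosenberg isomorphism}, Adv. Math. 194 (2005).

\bibitem[CL]{CL} Z. Chen, Z. Li, \emph{Bloch's conjecture for derived autoequivalences of K3 surfaces}, arXiv:2610.39368.

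\bibitem[CLZ]{CLZ} Z. Chen, Z. Li, R. Zhang, \emph{Bloch's conjecture for equivalences between twisted abelian surfaces and applications}, arXiv:2606.22323.

\bibitem[Del]{Del} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem[Fuj]{Fuj} A. Fujiki, \emph{A theorem on bimeromorphic maps of K\"ahler manifolds and its applications}, Publ. Res. Inst. Math. Sci. 17 (1981).

\bibitem[Gri]{Gri} P. Griffiths, \emph{On the periods of certain rational integrals, I, II}, Ann. of Math. 90 (1969).

\bibitem[HaT]{HaT} B. Hassett, Yu. Tschinkel, \emph{Hodge theory and Lagrangian planes on generalized Kummer fourfolds}, Mosc. Math. J. 13 (2013).

\bibitem[H1]{H1} D. Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999).

\bibitem[H2]{H2} D. Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

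\bibitem[H3]{H3} D. Huybrechts, \emph{Chow groups of K3 surfaces and spherical objects}, J. Eur. Math. Soc. 12 (2010).

\bibitem[HMS1]{HMS1} D. Huybrechts, E. Macr\`i, P. Stellari, \emph{Stability conditions for generic K3 categories}, Compos. Math. 144 (2008).

\bibitem[HMS2]{HMS2} D. Huybrechts, E. Macr\`i, P. Stellari, \emph{Derived equivalences of K3 surfaces and orientation}, Duke Math. J. 149 (2009).

\bibitem[HT1]{HT1} D. Huybrechts, R. Thomas, \emph{$\BP$-objects and autoequivalences of derived categories}, Math. Res. Lett. 13 (2006).

\bibitem[HT2]{HT2} D. Huybrechts, R. Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes}, Math. Ann. 346 (2010).

\bibitem[JL]{JL} C. Jiang, W. Liu, \emph{On numerically trivial automorphisms of compact hyperk\"ahler manifolds of dimension 4}, Math. Res. Lett. 31 (2024).

\bibitem[LYZ]{LYZ} Z. Li, X. Yu, R. Zhang, \emph{Bloch's conjecture for (anti-)autoequivalences on K3 surfaces}, arXiv:2305.10078.

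\bibitem[LL]{LL} E. Looijenga, V. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997).

\bibitem[Lut]{Lut} W. L\"utkebohmert, \emph{Formal-algebraic and rigid-analytic geometry}, Math. Ann. 286 (1990).

\bibitem[MSY]{MSY} D. Maulik, J. Shen, Q. Yin, \emph{On the Orlov conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, arXiv:2601.20289.

\bibitem[MW]{MW} G. Mongardi, M. Wandel, \emph{Automorphisms of O'Grady's manifolds acting trivially on cohomology}, Algebr. Geom. 4 (2017).

\bibitem[Og]{Og} K. Oguiso, \emph{No cohomologically trivial nontrivial automorphism of generalized Kummer manifolds}, Nagoya Math. J. 239 (2020).

\bibitem[Pri]{Pri} J. P. Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, Forum Math. Sigma 12 (2024); arXiv:1208.3111.

\bibitem[St]{St} The Stacks project authors, \emph{The Stacks project}.

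\bibitem[Tae]{Tae} L. Taelman, \emph{Derived equivalences of hyperk\"ahler varieties}, Geom. Topol. 27 (2023).

\bibitem[Tod]{Tod} Y. Toda, \emph{Deformations and Fourier--Mukai transforms}, J. Differential Geom. 81 (2009).

\bibitem[Ver]{Ver} M. Verbitsky, \emph{Cohomology of compact hyperk\"ahler manifolds and its applications}, Geom. Funct. Anal. 6 (1996).

\end{thebibliography}

\end{document}
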